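\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem*{main}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\def\ZM{\mathbb Z}\def\QM{\mathbb Q}\def\FM{\mathbb F}
\def\CM{\mathbb C}\def\EM{\mathbb E}\def\PM{\mathbb P}
\def\EC{\mathcal E}\def\HC{\mathcal H}\def\LC{\mathcal L}\def\NC{\mathcal N}
\def\UC{\mathcal U}\def\XC{\mathcal X}\def\YC{\mathcal Y}\def\ZC{\mathcal Z}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fl}{Fl}

\title{Torsion primes of flag varieties\\ and Lusztig's character formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
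\maketitle

\section*{Introduction}

\subsection*{Context and overview}

In 1980, Lusztig proposed a formula for the characters of the simple representations of a reductive group in characteristic $\ell$ \cite{Lu}. It holds when $\ell$ is very large, and Williamson showed that for $SL_N$ it fails for some primes which are exponentially large in $N$. In this paper we describe the set of primes for which it fails, up to a polynomial change of $N$. The same description applies to the primes dividing the torsion in the intersection cohomology of Schubert varieties. It follows that, if a weak form of Cram\'er's conjecture is true, the largest exceptional prime is \emph{doubly} exponential in a power of $N$.

\subsubsection*{Torsion in intersection cohomology}

In his thesis \cite{J}, Juteau studied perverse sheaves with integral and modular coefficients, and showed that the decomposition numbers of a Weyl group can be read off from the reduction modulo $\ell$ of intersection cohomology complexes on the nilpotent cone. Among the further directions, he singled out Schubert varieties. Soergel had related their torsion to Lusztig's formula \cite{So}. The formula was known for $\ell$ large enough \cite{AJS}, but nobody could say which primes were large enough, and the Coxeter number was expected to be the right bound.

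Let us call $\ell$ a \emph{torsion prime for $GL_N$} if the integral intersection cohomology complex of some Schubert variety in $GL_N/B$ has $\ell$-torsion in a stalk or a costalk. A torsion prime for $GL_N$ is one for $GL_{N+1}$. Braden found $2$-torsion for $GL_8$ \cite{WB}, and Polo showed that $\ell$ is a torsion prime for $GL_{4\ell}$ (see \cite{W1}). The theory of parity sheaves \cite{JMW} reduced the question to the ranks of intersection forms. Using it, Williamson proved, with an appendix written jointly with Kontorovich and McNamara, that the torsion primes grow at least exponentially with $N$ \cite{W1}. In the other direction, Fiebig gave an explicit bound beyond which Lusztig's formula holds \cite{F2}. It is doubly exponential, so that a wide gap remained.

We set
\begin{align*}
N(\ell)&=\min\{N\mid \ell\text{ is a torsion prime for }GL_N\},\\
N'(\ell)&=\min\{N<\ell/2\mid\text{Lusztig's formula fails for $SL_N$ in characteristic }\ell\},
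\end{align*}
where Lusztig's formula is taken for restricted weights.

\subsubsection*{Succinct integers}

We will see that these numbers are governed by the length of a description of $\ell$, and not by its size. For $s\ge2$, a positive integer $M<2^{2^s}$ is \emph{$s$-succinct} if there is a deterministic Turing machine, with binary alphabet and at most $s$ states, which computes the $i$-th binary digit of $M$ from the binary expansion of $i<2^s$, using at most $s$ cells. This is a form of space-bounded Kolmogorov complexity \cite{ABK}; another model of computation would only change $s$ polynomially. We set
\[
s(\ell)=\min\{s\mid \ell\text{ divides an $s$-succinct integer}\}.
\]
We always have $s(\ell)\le(\log \ell)^{O(1)}$ for $\ell>2$. But $s(\ell)$ can be far smaller: for a Mersenne prime, it is bounded by a polynomial in $\log\log\ell$.

\begin{main}
There is a constant $C$ such that, for every prime $\ell$,
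\[
s(\ell)^{1/C}\le N(\ell)\le s(\ell)^C .
\]
For all but finitely many primes $\ell$, the same inequalities hold for $N'(\ell)$.
\end{main}

The substance lies in the second inequality, which produces the torsion. Here is what the theorem says about growth.

\begin{maincor}
There are constants $C$, $N_0$ such that the following hold for $N\ge N_0$.
\begin{enumerate}[(i)]
\item There are at most $\exp(N^C)$ torsion primes for $GL_N$, and they are all smaller than $\exp(\exp(N^C))$.
\item If $m$ and $|r|$ are at most $\exp(N^{1/C})$ and $2^m+r>0$, then every prime factor of $2^m+r$ is a torsion prime for $GL_N$.
\item Assume that \emph{one} of the following statements is true:
\begin{enumerate}[(a)]
\item for some $A$ and all large $m$, there is a prime between $2^m$ and $2^m+\exp((\log m)^A)$;
\item for some $\delta>0$, a language in $\mathrm{PSPACE}$ requires circuits of size $2^{n^\delta}$ for all large input lengths $n$.
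\end{enumerate}
Then there is $\varepsilon>0$ such that, for all large $N$, some torsion prime for $GL_N$ exceeds $\exp(\exp(N^\varepsilon))$. If there are infinitely many Mersenne primes, this holds for infinitely many $N$.
\end{enumerate}
If we only consider primes $\ell>2N$, the same statements hold for the primes for which Lusztig's formula fails for $SL_N$.
\end{maincor}

The Main Theorem and parts (i) and (ii) are unconditional; part (iii) is not. Cram\'er's conjecture \cite{Cr} predicts a prime between $2^m$ and $2^m+O(m^2)$, so it implies (a). Thus Fiebig's bound cannot be replaced by $\exp(\exp(N^{o(1)}))$ without refuting Cram\'er's conjecture and proving that there are only finitely many Mersenne primes.

\subsection*{Detailed contents}

In Section~\ref{sec:prelim}, we state the results that we use. In Section~\ref{sec:graphs}, we attach to a directed graph a Bott--Samelson variety having a smooth fiber, whose intersection form is given by a product of linear forms indexed by the edges. The idea of forcing a subexpression so as to obtain a prescribed Euler class is due to Williamson \cite{W1,W2}. His forms are $1\times1$ matrices, and such a form cannot detect a doubly exponential prime: we need matrices of exponential size.

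In Section~\ref{sec:operators}, we obtain them as direct summands. A small graph with a symmetry of order two provides a plane carrying three independent quadratic forms. Using $n$ copies of it, we realize any sufficiently small local perturbation of the identity of $(\QM^2)^{\otimes n}$.

In Section~\ref{sec:machines}, we encode a computation in such a perturbation, with a clock of the kind used by Feynman and Kitaev \cite{KSV}. Since the perturbation is small, each step of the computation costs a small factor. The main point of that section is to pay for an exponentially long computation, by raising a congruence to a high power. In Section~\ref{sec:converse}, we prove the converse inequality and conclude.

\subsection*{Perspectives}

We have made no attempt to control $C$, which is large. The right exponent of $N$ in the double exponential remains to be found.

Removing the hypotheses in (iii) is a problem in number theory. All the torsion primes for $GL_N$ divide one integer which can be computed in time $\exp(N^C)$. So the conclusion of (iii) gives a deterministic algorithm, of quasi-polynomial running time in $k$, which writes down an integer having a prime factor with at least $k$ digits. We know of no such algorithm; see \cite{TCH,OS} for the related problem of finding primes.

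\section{Preliminaries}\label{sec:prelim}

\subsection{Intersection forms}

Varieties are complex, $\FM$ denotes $\FM_\ell$, and $\EM$ denotes $\QM$ or $\FM$. Let $G=GL_N$. For $w$ in the Weyl group, we have the indecomposable parity sheaf $\EC_w(\EM)$ on $G/B$, and $\EC_w(\QM)$ is the intersection cohomology complex. We use the following facts from \cite[\S\S2--4]{JMW}.

Let $\pi:\XC\to G/B$ be a generalized Bott--Samelson map, that is, the multiplication map on $P_1\times^B\cdots\times^BP_r/B$ for some standard parabolic subgroups $P_i$. Then $\pi_*\EM$ is a direct sum of shifts of the $\EC_x(\EM)$. Let $m_x(\pi,\EM)$ be the number of summands which are shifts of $\EC_x(\EM)$. It is the rank of the intersection form at $x$, or equivalently the rank of the map from the costalk to the stalk of $\pi_*\EM$ along the Schubert cell of $x$. In particular, let $\Sigma$ be a normal slice to this cell at $x$. If the fiber $\pi^{-1}(x)$ is smooth, with normal bundle $\NC$ in $\pi^{-1}(\Sigma)$, then
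\begin{equation}\label{eq:euler}
m_x(\pi,\EM)=\rk\bigl(\text{multiplication by }c_{\rm top}(\NC)\text{ on }H^*(\pi^{-1}(x),\EM)\bigr).
\end{equation}
We will apply this to maps to a partial flag variety $G/P'$. Pulling back along $G/B\to G/P'$ reduces this case to the previous one, with the same slices.

The prime $\ell$ is not a torsion prime if and only if the stalks of $\EC_w(\FM)$ and $\EC_w(\QM)$ have the same dimension for all $w$ \cite{JMW,WB}. The dimensions of the stalks of $\pi_*\EM$ do not depend on $\EM$. By triangularity, we get:

\begin{lem}\label{lem:torsion}
If $m_x(\pi,\FM)\ne m_x(\pi,\QM)$ for some $\pi$ and $x$, then $\ell$ is a torsion prime for $GL_N$. If equality holds for all $x$ and all the Bott--Samelson maps attached to reduced words, then it is not.
\end{lem}

\subsection{Lusztig's formula}

Assume that $\ell>2N$. We need two implications.
\begin{itemize}
\item[(L1)] If Lusztig's formula holds for $SL_N$ in characteristic $\ell$, then $\ell$ is not a torsion prime for $GL_N$. This is Soergel's theorem \cite{So}, in the form used in \cite{W1}. (The formula for restricted weights implies the original one, by \cite{Ka}.)
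\item[(L2)] Consider the affine flag variety of $GL_N$. If the stalks of $\EC_w(\FM)$ and $\EC_w(\QM)$ have the same dimension for all $w$ of length at most $N^3$, then Lusztig's formula holds for $SL_N$ in characteristic $\ell$. This follows from \cite{F1,FW}, where only the elements below those attached to restricted alcoves are needed.
\end{itemize}

\subsection{Computations in small space}\label{subsec:space}

The sum and the product of a list of integers, Euclidean division, and the characteristic polynomial of an integer matrix can be computed in space polylogarithmic in the length of the input \cite{HAB,Be}. We will apply this to inputs of length $\exp(s^{O(1)})$ whose digits can be computed in space $s^{O(1)}$. Recomputing these digits whenever they are needed, we can then compute each digit of the output in space $s^{O(1)}$.

\section{Graphs and Schubert varieties}\label{sec:graphs}

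\begin{defi}
A \emph{network} $\Gamma$ is a directed graph without multiple edges, whose vertices are numbered so that $u<v$ for each edge $(u,v)$, together with a size $n_v\ge2$ for each vertex. We require each vertex of size greater than $2$ to be a source or a sink. Each edge $e$ has size $n_e=2$. Letting $c$ run over the vertices and the edges, we set
\[
N_\Gamma=\sum_c n_c,\qquad A_\Gamma=\ZM[x_c]/(x_c^{n_c}),\qquad
E_\Gamma=\prod_{e=(u,v)}(x_u+x_e)(x_e+x_v)\in A_\Gamma .
\]
\end{defi}

To \emph{integrate} over some of the variables is to take the coefficient of the product of the corresponding $x_c^{n_c-1}$. The rank of multiplication by $E_\Gamma$ is the rank of the form $(f,g)\mapsto\int fgE_\Gamma$, which we call the form of $\Gamma$.

\begin{theo}\label{th:network}
If the form of $\Gamma$ has smaller rank over $\FM$ than over $\QM$, then $\ell$ is a torsion prime for $GL_{N_\Gamma}$.
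\end{theo}

The rest of this section is devoted to the proof. We write $N=N_\Gamma$.

\subsection{A wiring diagram}

We take $N$ strands, grouped in \emph{cables}: each vertex or edge $c$ is a cable of $n_c$ adjacent strands. We order the edges by saying that $(u,v)$ comes before $(u',v')$ if $v>v'$, or if $v=v'$ and $u>u'$. Initially the cables are, from left to right: the vertex $1$, the edges leaving it (in this order), the vertex $2$, the edges leaving it, and so on.

The edges now move one at a time, in the same order. When the turn of $e=(u,v)$ comes, it is immediately to the right of $u$, say in positions $i,i+1$. We move it to the right until it is immediately to the left of $v$. If it passes $\delta$ strands, we write down the letters
\begin{equation}\label{eq:turn}
s_{i-1},\quad (s_{i+1}s_i)(s_{i+2}s_{i+1})\cdots(s_{i+\delta}s_{i+\delta-1}),\quad s_{i+\delta+1}.
\end{equation}
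The $2\delta$ letters in the middle are the \emph{crossings} of the diagram. The first and last letters are \emph{contacts}, with $u$ and $v$ respectively; they do not move the strands of the diagram. Let $(s_{i_1},\dots,s_{i_r})$ be the word obtained after all the turns.

\begin{lem}\label{lem:nested}
If $e=(u,v)$ passes an edge $e'=(u',v')$ during its turn, then $[u',v']\subsetneq[u,v]$. In particular, two strands cross at most once.
\end{lem}

\begin{proof}
If $e'$ has not moved yet, then $u\le u'<v$, and $e'$ comes after $e$, so $v'<v$. If $e'$ has already moved, then $u<v'\le v$, and $e'$ comes before $e$, so $v'=v$ and $u'>u$.
\end{proof}

Label each initial position by its cable. A subword of our word permutes these labels.

\begin{lem}\label{lem:forced}
The only subword which brings the labels to the final positions of their cables consists of all the crossings and no contact.
\end{lem}

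\begin{proof}
We prove this for the letters \eqref{eq:turn} of $e=(u,v)$, by decreasing induction on $v-u$. Outside its own turn, the positions of the cable $e$ are involved only in crossings belonging to longer edges, by Lemma~\ref{lem:nested}. These are all used, by induction. So the two labels $e$ are in positions $i,i+1$ at the beginning of the turn of $e$, and in positions $i+\delta,i+\delta+1$ at its end.

If the first contact were used, a label $e$ would go to position $i-1$ and stay there until the end of the turn. If the last contact were used, position $i+\delta+1$ would receive the label from position $i+\delta+2$, which is not $e$. So neither is used. The sum of the positions of the two labels must increase by $2\delta$, and each crossing increases it by at most $1$. Hence all the crossings are used.
\end{proof}

\subsection{The fiber and its normal bundle}

Write $\CM^N=\bigoplus V_c$, where $V_c$ is spanned by the basis vectors in the initial positions of $c$. The initial and the final order of the cables define two partial flags of partial sums of the $V_c$. Let $G/P'$ be the variety of partial flags of the same type as the final one, and let $x\in G/P'$ be the final one.

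Let $\XC$ be the variety of sequences of complete flags $(F^0,\dots,F^r)$ such that $F^0$ refines the initial partial flag, and $F^j$ differs from $F^{j-1}$ at most in dimension $i_j$. The last flag defines a generalized Bott--Samelson map $\pi:\XC\to G/P'$. Let $\YC=\pi^{-1}(x)$.

Given a complete flag in each $V_c$, we obtain a point of $\YC$: we define $F^j$ by interleaving these flags as the diagram prescribes after $j$ letters. This embeds $\ZC=\prod_c\Fl(V_c)$ in $\YC$. The restriction of the tangent bundle of $\XC$ to $\ZC$ is filtered by $T\ZC$ and by the line bundles
\[
\LC_j=\Hom(F^j_{i_j}/F^j_{i_j-1},\,F^j_{i_j+1}/F^j_{i_j}),\qquad 1\le j\le r.
\]

\begin{lem}
We have $\YC=\ZC$.
\end{lem}

\begin{proof}
Let $T$ be the diagonal torus, and $S\subset T$ the subtorus acting by scalars on each $V_c$. Each letter involves two different cables, so $S$ acts non-trivially on each $\LC_j$. Thus $\ZC$ is a connected component of $\XC^S$. Each connected component of $\YC^S$ contains a $T$-fixed point, which lies in $\ZC$ by Lemma~\ref{lem:forced}. So $\YC^S=\ZC$.

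Choose a one-parameter subgroup of $S$ having the same fixed points as $S$. If a point of $\YC$ were not fixed, its two limits would lie in $\ZC$, and an ample equivariant line bundle would have different weights at these two points. This is impossible since $\ZC$ is connected.
\end{proof}

By equivariance, $\pi$ is locally the product of the Schubert cell of $x$ with its restriction over a normal slice. By Lemma~\ref{lem:nested}, the dimension $l$ of this cell is the number of crossings. So the class of $\NC$ in the Grothendieck group of vector bundles on $\ZC$ is $\sum_j[\LC_j]-l$. When a cable $c$ passes a cable $c'$, the corresponding $[\LC_j]$ add up to the class of the trivial bundle $\Hom(V_{c'},V_c)$. Hence $[\NC]$ is the sum of the $[\LC_j]$ over the contacts.

On $\Fl(V_c)$, let $a_c$ be the opposite of the Chern class of the first line, and $b_c$ the Chern class of the last quotient line. For a contact between $c$ on the left and $c'$ on the right, we have $c_1(\LC_j)=-(b_c+a_{c'})$. Therefore
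\[
c_{\rm top}(\NC)=\prod_{e=(u,v)}(b_u+a_e)(b_e+a_v).
\]
If $n_c=2$ then $a_c=b_c$. If $n_c>2$ then at most one of $a_c$, $b_c$ occurs in this product. In both cases we call this class $x_c$, and $H^*(\Fl(V_c),\ZM)$ is free over $\ZM[x_c]/(x_c^{n_c})$. So $H^*(\ZC,\ZM)$ is a free $A_\Gamma$-module, and $c_{\rm top}(\NC)=E_\Gamma$. Theorem~\ref{th:network} now follows from \eqref{eq:euler} and Lemma~\ref{lem:torsion}. \qed

\section{Local operators}\label{sec:operators}

In this section and the next one, $\ell$ is odd. We set
\[
I=\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad
X=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]

\subsection{Linear forms}\label{subsec:linear}

Let $\varphi=\sum a_jx_j$ be a linear form in the variables of some sinks of a network, with non-negative integer coefficients, and suppose that $a=\sum a_j\ge2$. Let us add a source $z$ of size $a$ and, for each $j$, add $a_j$ paths of length two from $z$ to $j$, through new vertices of size $2$. This increases $N_\Gamma$ by $7a$. Each path contributes a factor
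\[
(x_z+q_1)(q_1+q_2)(q_2+q_3)(q_3+x_j),\qquad q_i^2=0,
\]
whose integral over the $q_i$ is $x_z+x_j$. The coefficient of $x_z^{a-1}$ in $\prod(x_z+x_j)^{a_j}$ is $\varphi$. So the integral of the new factors over the new variables is $\varphi$. We will say that we have \emph{attached} $\varphi$.

\subsection{A plane with three quadratic forms}\label{subsec:plane}

Let $\Gamma_0$ be the network with two sources of size $3$, three sinks of sizes $2,3,3$, and an edge from each source to each sink. We denote by $y,y'$ the variables of the sources, by $\alpha_1,\alpha_2,\alpha_3$ those of the sinks, and by $t_i,t'_i$ those of the edges. Exchanging the two sources defines an involution which fixes $E_{\Gamma_0}$ and the $\alpha_i$.

For $f$ a polynomial in $y$ and the $t_i$, let $\beta(f)$ be the coefficient of $y^2t_1t_2t_3$ in $f\prod_i(y+t_i)(t_i+\alpha_i)$. Using $(y+t_i)(t_i+\alpha_i)=y\alpha_i+t_i(y+\alpha_i)$ we find, for $\{i,j,k\}=\{1,2,3\}$,
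\begin{gather*}
\beta(1)=\alpha_1+\alpha_2+\alpha_3,\qquad
\beta(y)=\alpha_1\alpha_2+\alpha_1\alpha_3+\alpha_2\alpha_3,\qquad
\beta(t_i)=\alpha_i(\alpha_j+\alpha_k),\\
\beta(t_i^2)=0,\qquad \beta(yt_i)=\beta(t_it_j)=\alpha_1\alpha_2\alpha_3.
\end{gather*}
Let $V$ be the free $\ZM[\frac12]$-module with basis $y,t_1,t_2,t_3$. The map $f\mapsto f-f'$ identifies it with the anti-invariant linear forms. For $f,g\in V$, the integral of $(f-f')(g-g')E_{\Gamma_0}$ over the variables other than the $\alpha_i$ is $-2Q(f,g)$, where
\[
Q(f,g)=\beta(f)\beta(g)-\beta(1)\beta(fg)\in\ZM[\tfrac12][\alpha_1,\alpha_2,\alpha_3]/(\alpha_1^2,\alpha_2^3,\alpha_3^3).
\]
This is homogeneous of degree $4$, one less than the top degree. So to each linear form $\varphi$ in the $\alpha_i$ corresponds the symmetric bilinear form $Q_\varphi=\int\varphi\,Q$ on $V$.

\begin{lem}\label{lem:plane}
There is a decomposition $V=V_1\oplus V_2$ which is orthogonal for all the $Q_\varphi$, and a basis of $V_1$ in which the forms attached to
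\[
3\alpha_1+\alpha_2+\alpha_3,\qquad 2\alpha_3-2\alpha_2,\qquad 5\alpha_1-\alpha_2-\alpha_3
\]
have matrices $I$, $X$, $Z$ respectively.
\end{lem}

\begin{proof}
Let $V_1$ be spanned by $t_2,t_3$, and $V_2$ by $t_1$ and $2y-t_2-t_3$. If $f$ is either of the last two elements, then $\beta(f)=\alpha_1(\alpha_2+\alpha_3)$ and $\beta(ft_2)=\beta(ft_3)=\alpha_1\alpha_2\alpha_3$. Since $\alpha_1^2=0$, we get $Q(f,t_2)=Q(f,t_3)=0$. Moreover,
\[
Q(t_2,t_2)=\alpha_2^2\alpha_3^2+2\alpha_1\alpha_2^2\alpha_3,\quad
Q(t_2,t_3)=\alpha_2^2\alpha_3^2,\quad
Q(t_3,t_3)=\alpha_2^2\alpha_3^2+2\alpha_1\alpha_2\alpha_3^2.
\]
So the quadratic forms $Q_{\alpha_1},Q_{\alpha_2},Q_{\alpha_3}$ take the values $(\mu+\nu)^2$, $2\nu^2$, $2\mu^2$ on $\mu t_2+\nu t_3$. In the coordinates $\xi=2(\mu+\nu)$ and $\eta=\mu-\nu$, the three forms of the statement become $\xi^2+\eta^2$, $2\xi\eta$ and $\xi^2-\eta^2$.
\end{proof}

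\subsection{Symmetric operators}

\begin{theo}\label{th:sym}
Fix $d\ge3$, and let $n\ge d$. Consider
\[
H=1+\sum_{\tau=1}^t h_\tau P_\tau,\qquad h_\tau\in2^{-b}\ZM,\qquad |h_\tau|\le(2^dtn)^{-d},
\]
where each $P_\tau$ is a tensor product of $n$ matrices in $\{I,X,Z\}$, at most $d$ of which differ from $I$. If $\det H\equiv0\pmod\ell$, then $N(\ell)=O(2^b(t+n)n)$.
\end{theo}

\begin{proof}
We start with $n$ disjoint copies of $\Gamma_0$. For the $k$-th copy, let $I_k,X_k,Z_k$ denote the three linear forms of Lemma~\ref{lem:plane}, and set $\Lambda=\sum_kI_k$. We will compute modulo the ideal $J$ generated by the products of two $\alpha$-variables of the same copy. A polynomial of degree $n$ in the $\alpha$-variables is then a linear combination of products of one form $I_k$, $X_k$ or $Z_k$ for each $k$. We identify it with the corresponding matrix of size $2^n$.

\smallskip
\emph{A product of linear forms.} For each $\tau$, choose $d$ tensor positions outside which the factors of $P_\tau$ are $I$, and let $p_{\tau,1},\dots,p_{\tau,d}$ be the linear forms corresponding to the factors in these positions. Set
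\[
m=2^{d-1}t,\qquad \theta_\tau=(-2)^{d-1}d\binom md\binom nd h_\tau .
\]
The hypothesis implies $|\theta_\tau|\le\frac14$. Let $\psi_1,\dots,\psi_m$ be the linear forms
\[
\epsilon_1\theta_\tau\,p_{\tau,1}+\tfrac14(\epsilon_2p_{\tau,2}+\dots+\epsilon_dp_{\tau,d}),
\]
where $1\le\tau\le t$ and the $\epsilon_i$ are signs with product $1$. Modulo $J$ we have $p_{\tau,i}^2=0$. The sum over these signs of a non-empty proper subproduct of the $\epsilon_i$ is zero. Hence the power sums of the $\psi_j$ of degrees $1,\dots,d-1$ vanish, and
\[
\sum_j\psi_j^d=2^{1-d}\,d!\sum_\tau\theta_\tau\,p_{\tau,1}\cdots p_{\tau,d}.
\]
By Newton's identities, the elementary symmetric functions $e_1,\dots,e_{d-1}$ of the $\psi_j$ vanish, and $e_d$ is $(-1)^{d-1}/d$ times this sum. Since $\Lambda^n=n!\cdot1$ and $p_{\tau,1}\cdots p_{\tau,d}\,\Lambda^{n-d}=(n-d)!\,P_\tau$, we obtain
\begin{equation}\label{eq:ed}
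e_d(\Lambda+\psi_1,\dots,\Lambda+\psi_m)\,\Lambda^{n-d}=\binom md\,n!\;H\pmod J.
\end{equation}

\emph{The network.} Let $\Delta=2^{b+2}$. The coefficients of each form $\Delta(\Lambda+\psi_j)$ are positive integers, at most $5\Delta$. We add a sink of size $m-d+1$, with variable $\omega$. As in \S\ref{subsec:linear}, we attach the $m$ forms $\omega+\Delta(\Lambda+\psi_j)$, and $n-d$ times the form $\Lambda$. This gives a network $\Gamma$ with $N_\Gamma=O(2^b(t+n)n)$. The integral of the new factors of $E_\Gamma$ over all the new variables, including $\omega$, is $\Delta^d$ times the left-hand side of \eqref{eq:ed}.

\smallskip
\emph{A direct summand.} We work over $\ZM[\frac12]$. The group $(\ZM/2)^n$ acts on $A_\Gamma$ through the involutions of the copies of $\Gamma_0$, and it preserves the form of $\Gamma$. Consider the isotypic component on which each involution acts by $-1$. It is zero in degrees less than $n$, and its part of degree $n$ is $V^{\otimes n}$, spanned by the products of one anti-invariant linear form from each copy. The form of $\Gamma$ pairs degree $n$ with itself. So $V^{\otimes n}$ is an orthogonal direct summand of $A_\Gamma$.

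Let us compute the form on $V^{\otimes n}$, integrating first over the new variables. Since $Q$ has degree one less than the top degree, the ideal $J$ does not contribute. Lemma~\ref{lem:plane} then shows that $V_1^{\otimes n}$ is an orthogonal direct summand, with Gram matrix
\[
(-2)^n\Delta^d\binom md\,n!\;H .
\]
This is invertible over $\QM$, because $\sum|h_\tau|<1$, and it is singular modulo $\ell$. The rank of the complementary summand cannot increase modulo $\ell$. We conclude by Theorem~\ref{th:network}.
\end{proof}

\subsection{Non-symmetric operators}

\begin{prop}\label{prop:nonsym}
For $n\ge10$ and $t\ge1$, there is a positive integer $b=O(\log nt)$, depending only on $n$ and $t$, with the following property. Let $W=\sum_{\tau=1}^tw_\tau W_\tau$, where $w_\tau\in\{2^{-b},2^{-b-1}\}$, and $W_\tau$ is a matrix of zeros and ones acting on at most five of the factors of $(\QM^2)^{\otimes n}$. If $\det(1-W)\equiv0\pmod\ell$, then $N(\ell)\le(nt)^{O(1)}$.
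\end{prop}

\begin{proof}
Let $H={}^t(1-W)(1-W)$. Then $H-1$ is a sum of $O(t^2)$ real symmetric operators, each acting on at most ten factors, with entries in $2^{-2b-2}\ZM$ and of size $O(2^{-b})$. We expand them in tensor products of the Pauli matrices $I,X,Y,Z$, where $Y=iXZ$. We get $O(t^2)$ terms, with coefficients in $2^{-2b-12}\ZM$ and of size $O(2^{-b})$.

In this expansion, let us replace each tensor factor by two, and substitute
\[
I\mapsto I\otimes I,\qquad X\mapsto X\otimes I,\qquad Y\mapsto Z\otimes X,\qquad Z\mapsto Z\otimes Z.
\]
We obtain a matrix $\tilde H$. For a suitable $b=O(\log nt)$, it satisfies the conditions on the terms in Theorem~\ref{th:sym}, with $d=20$.

The images of $X,Y,Z$ are anticommuting involutions. Their product $X\otimes XZ$ commutes with them, has square $-1$, and has trace $0$. Over $\overline\FM$, it therefore has an eigenspace of dimension $2$ on which, in a suitable basis, the three images act as $X,Y,Z$. The $n$-th tensor power of this eigenspace is stable under $\tilde H$, which acts on it as $H$. So $\det\tilde H\equiv0\pmod\ell$, and Theorem~\ref{th:sym} applies.
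\end{proof}

\section{Succinct integers}\label{sec:machines}

\subsection{Weighted machines}

A \emph{machine of size $\sigma$} consists of the set of states $\{0,1\}^\sigma$, an initial state $x_0$, and three partial maps $f_0,f_1,f_2$ from states to states. We require the domains and the values of these maps to be computed by Boolean circuits having at most $\sigma$ gates, of fan-in two.

Given an integer $c$, we give weight $2^{-c}$ to a step by $f_0$ or $f_1$, and weight $2^{-c-1}$ to a step by $f_2$. A \emph{run} is a sequence of steps from $x_0$ back to $x_0$, with no intermediate visit to $x_0$. Its weight is the product of the weights of its steps. We only consider machines in which every cycle reachable from $x_0$ passes through $x_0$, so that there are finitely many runs.

\begin{prop}\label{prop:machine}
There is a positive integer $c\le\sigma^{O(1)}$, depending only on $\sigma\ge2$, with the following property. If the total weight of the runs of a machine of size $\sigma$ is congruent to $1$ modulo $\ell$, then $N(\ell)\le\sigma^{O(1)}$.
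\end{prop}

\begin{proof}
We add $O(\sigma)$ work bits, initially zero. We implement $f_j$ by a program which evaluates the gates into the work bits, tests the domain, copies the result to the state, and clears the work bits. Each instruction either overwrites a bit by a function of at most two bits, or stops the program unless a given bit is $1$. We pad the three programs to the same length $T=O(\sigma)$, depending only on $\sigma$.

We also add one clock bit for each intermediate stage of each program, and a last one for their common beginning and end. To an instruction $\tau$, we attach a matrix $W_\tau$ acting on at most three data bits and two clock bits. It sends a basis vector to zero unless the clock bits of the stages before and after $\tau$ are $1$ and $0$. In that case it exchanges them and executes $\tau$, the result being zero if the program stops.

The numbers of bits and of instructions depend only on $\sigma$. Let $b$ be given by Proposition~\ref{prop:nonsym}. We set $w_\tau=2^{-b}$, except for one instruction of $f_2$, for which $w_\tau=2^{-b-1}$. Let $W=\sum w_\tau W_\tau$ and $c=bT$.

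Consider the basis vector given by $x_0$, zero work bits, and the clock at the beginning. The basis vectors reachable from it span a $W$-stable subspace. On this subspace, $W$ is the matrix of a weighted directed graph in which all the cycles pass through one vertex. These cycles correspond to the runs, with the same weights. Since no two of them are disjoint, the determinant of $1-W$ on this subspace is $1$ minus the total weight of the runs. So $\det(1-W)\equiv0\pmod\ell$, and Proposition~\ref{prop:nonsym} applies.
\end{proof}

\subsection{Paying for a long computation}

\begin{theo}\label{th:upper}
If an odd prime $\ell$ divides an $s$-succinct integer $M$, then $N(\ell)\le s^{O(1)}$.
\end{theo}

\begin{proof}
We may assume that $s$ is large. Let $c$ be a positive integer such that $g=c(s+2)$ is less than $2^s$; we will choose it at the end. All the polynomial bounds below are independent of $c$.

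\smallskip
\emph{A small number congruent to $1$.} Let $L=2^s+g$, and let $M'$ be the remainder of $2^L$ modulo $M$. Since $M'<2^{2^s}$, we can write
\[
\rho=\frac{M'}{2^L}=\sum_{u\in\UC}2^{-u},\qquad \UC\subset\{g+1,\dots,g+2^s\}.
\]
We have $\rho\equiv1\pmod\ell$. By \S\ref{subsec:space}, membership in $\UC$ can be decided in space $s^{O(1)}$, hence in at most $T_1=2^{s^{O(1)}}$ steps. Let $k=2^{s+4}T_1$. We will construct a machine whose runs have total weight
\[
\rho^k=\sum_{(u_1,\dots,u_k)\in\UC^k}2^{-(u_1+\dots+u_k)}.
\]

\emph{First phase.} We define a nondeterministic recursive procedure $\mathcal D(K,a)$, where $K$ is an interval whose cardinality is a power of $2$, and $a\ge0$ is an integer. It modifies an integer register $D$.
\begin{itemize}
\item If $K=\{u\}$, it tests whether $u\in\UC$. If $a>0$ and $u\notin\UC$, it aborts. Otherwise it adds $au$ to $D$.
\item If $|K|>1$, it makes $a$ binary choices, and counts the number $a'$ of zeros among them. Then it calls $\mathcal D(K',a')$ and $\mathcal D(K'',a-a')$, where $K'$ and $K''$ are the two halves of $K$.
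\end{itemize}
The machine starts with $D=0$ and calls $\mathcal D(\{g+1,\dots,g+2^s\},k)$. We may think of $k$ numbered items going down a binary tree, the items at each node making their choices in increasing order. Thus the executions which do not abort are in bijection with the sequences $(u_1,\dots,u_k)\in\UC^k$, and such an execution adds $u_1+\dots+u_k$ to $D$.

One step of the machine is one of the following: a binary choice, with the update of the counters; a step of the membership test; the entry into a call or the exit from it, with the addition of $au$ if needed. The choices use $f_0$ and $f_1$, and the other steps use $f_0$. There are $sk$ choices. Since the membership test is run only once for each $u$, there are at most $2^sT_1+2^{s+3}\le k$ other steps.

In addition, each step subtracts $c$ from $D$. So, at the end of the first phase,
\[
D>kg-c(s+1)k=ck\ge c(c+1).
\]

\emph{Second phase.} As long as $c$ does not divide $D$, the machine subtracts $c+1$ from $D$, using $f_2$. This happens at most $c-1$ times, so $D$ remains positive. Then it repeatedly subtracts $c$, using $f_0$. The step which would make $D$ zero returns instead to the initial state, which is marked so that it occurs at no other time.

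Each step of weight $2^{-e}$ has subtracted $e$ from $D$. Hence the run corresponding to $(u_1,\dots,u_k)$ has weight $2^{-(u_1+\dots+u_k)}$, and the total weight of the runs is $\rho^k\equiv1\pmod\ell$. All the executions abort or return to $x_0$, so there is no other reachable cycle.

\smallskip
\emph{The choice of $c$.} The state consists of a stack of depth $s+1$, the tape of the membership test, and a few registers. Each of these has $s^{O(1)}$ bits, and a step is computed by a circuit of size $s^{O(1)}$. So the machine has size $\sigma=s^{O(1)}$, where $\sigma$ can be taken independent of $c$. We now take for $c$ the integer attached to $\sigma$ by Proposition~\ref{prop:machine}. It is polynomial in $s$, so $c(s+2)<2^s$ for $s$ large, and that proposition gives the result.
\end{proof}

\section{The converse, and the growth of torsion}\label{sec:converse}

\subsection{An integer divisible by all the exceptional primes}

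\begin{prop}\label{prop:lower}
For each $N\ge2$ there is an $N^{O(1)}$-succinct integer $D_N$ which is divisible by all the torsion primes for $GL_N$, and by all the primes $\ell>2N$ for which Lusztig's formula fails for $SL_N$.
\end{prop}

\begin{proof}
Let $\pi:\XC\to\mathcal{F}l$ be the Bott--Samelson map of a reduced word $(s_1,\dots,s_r)$, with $r\le N^3$, where $\mathcal{F}l$ is the finite or the affine flag variety of $GL_N$. Let $T$ be the diagonal torus, extended by loop rotation in the affine case. We set $R=H^*_T(\mathrm{pt},\EM)$ and $\HC=H^*_T(\XC,\EM)$.

The $R$-module $\HC$ is free, with basis the squarefree monomials in the classes of the $r$ standard divisors. The fixed points of $\XC$ are indexed by $\epsilon\in\{0,1\}^r$. The restriction of the $j$-th divisor class to $\epsilon$ is zero if $\epsilon_j=1$, and is the root $s_1^{\epsilon_1}\cdots s_{j-1}^{\epsilon_{j-1}}(\alpha_{s_j})$ otherwise, up to a global sign. Note that the roots are non-zero over $\EM$. Let $K_x$ (resp.\ $K_{>x}$) be the submodule of the classes in $\HC$ which vanish at all the fixed points lying over $x$ (resp.\ over some $y>x$). We claim that
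\begin{equation}\label{eq:mult}
m_x(\pi,\EM)=\dim_\EM\ (K_{>x}+K_x+R_+\HC)/(K_x+R_+\HC).
\end{equation}

Indeed, the preimage of an open union of Schubert cells is an open union of Bia\l ynicki-Birula cells of $\XC$. The fiber $\pi^{-1}(x)$ is a closed union of such cells, for a cocharacter chosen so that $x$ is repulsive. So the equivariant cohomology of each of these subvarieties is a free $R$-module, is a quotient of $\HC$, and injects into that of the fixed points. It follows that $\HC/K_x$ is the equivariant stalk of $\pi_*\EM$ at $x$. The equivariant costalk along the cell of $x$ is the kernel of the restriction from the cells $y\ge x$ to the cells $y>x$, so $K_{>x}$ maps onto it. Reducing modulo $R_+$, we get \eqref{eq:mult}.

Only the degrees at most $2r$ contribute to \eqref{eq:mult}. If $\phi$ and $\psi$ are linear maps with the same source, then $\dim\phi(\ker\psi)=\rk(\phi,\psi)-\rk\psi$. So \eqref{eq:mult} expresses $m_x(\pi,\EM)$ as a signed sum of ranks over $\EM$ of integer matrices which do not depend on $\EM$. These matrices have size $\exp(N^{O(1)})$. Their entries are coefficients of products of at most $r$ explicit linear forms, and can be computed in space $N^{O(1)}$.

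For such a matrix $A$, let $\delta(A)$ be the absolute value of the lowest non-zero coefficient of the characteristic polynomial of ${}^tA\,A$. It is the sum of the squares of the minors of size $\rk_\QM A$. If $\ell\nmid\delta(A)$, then $A$ has the same rank over $\FM$ as over $\QM$. Let $D_N$ be the product of the $\delta(A)$, over all these matrices, all words and all $x$. By \S\ref{subsec:space}, it is $N^{O(1)}$-succinct.

If $\ell\nmid D_N$, then $m_x(\pi,\FM)=m_x(\pi,\QM)$ for all our $\pi$ and $x$. By Lemma~\ref{lem:torsion}, $\ell$ is not a torsion prime. The same triangularity argument gives the hypothesis of (L2), so Lusztig's formula holds if $\ell>2N$.
\end{proof}

\subsection{Proof of the Main Theorem}

Theorem~\ref{th:upper} gives $N(\ell)\le s(\ell)^C$ for odd $\ell$, and we have $N(2)\le8$. Proposition~\ref{prop:lower} gives $s(\ell)\le N(\ell)^C$, and also $s(\ell)\le N'(\ell)^C$ whenever $N'(\ell)$ is defined. Finally, $N(\ell)\le(\log\ell)^{O(1)}<\ell/2$ for $\ell$ large. For such $\ell$, (L1) shows that $N'(\ell)$ is defined and that $N'(\ell)\le N(\ell)$. \qed

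\subsection{Proof of the Corollary}

Part (i) follows from Proposition~\ref{prop:lower}, since $D_N$ has at most $\exp(N^{O(1)})$ digits. If $m$ and $|r|$ are at most $2^t$, then $2^m+r$ is $t^{O(1)}$-succinct, which gives (ii).

For (iii), take $m=\lfloor\exp(N^{\varepsilon'})\rfloor$ with $\varepsilon'>0$ small. It is enough to find a prime which is at least $2^{m-1}$ and is $(\log m)^{O(1)}$-succinct. Under (a), the prime of the hypothesis will do.

Under (b), we use the Nisan--Wigderson generator, together with the reduction from worst-case to average-case hardness \cite{NW,STV}; compare \cite{ABK,OS}. For any fixed $A$ and all large $m$, it provides a map $\{0,1\}^t\to\{0,1\}^m$, with $t=(\log m)^{O(1)}$, such that each output bit can be computed in space $(\log m)^{O(1)}$, and whose image meets every set of density at least $1/m^2$ recognized by a circuit of size $m^A$. For a suitable $A$, the primes between $2^{m-1}$ and $2^m$ form such a set, by \cite{AKS} and Chebyshev's estimate. So one of them is in the image. Storing its preimage in the states of the Turing machine, we see that it is $(\log m)^{O(1)}$-succinct.

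The assertion about Mersenne primes follows from (ii) with $r=-1$. The statements about Lusztig's formula follow from (L1) and Proposition~\ref{prop:lower}. \qed

\end{document}
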